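\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=3cm]{geometry}

\DeclareMathOperator{\UST}{UST}
\DeclareMathOperator{\st}{st}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\set}[1]{\left\{{#1}\right\}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Universal Steiner trees and Sperner's lemma]{Universal Steiner trees, Sperner's lemma and a nearly log-squared lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
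A universal Steiner tree of a rooted graph, a notion due to Jia, Lin, Noubir, Rajaraman and Sundaram (2005), is a single spanning tree that connects every set of terminals to the root at nearly optimal cost. The best published lower bound for its approximation ratio on $n$-vertex graphs has order $\log n$. We prove that a logarithmic ratio is not attainable: there are unweighted graphs in which every spanning tree has ratio $\Omega((\log n/\log\log n)^2)$. In our examples the ratio drops to its square root if the tree may be random, or may use pairs of vertices that are not edges. Finally, every weighted graph has a spanning tree with ratio $O(\sqrt m\log n)$ on all sets of at most $m$ terminals. Together, these bounds determine up to a factor $(\log\log n)^2$ the number of terminals from which shortest path trees can be improved upon.
\end{abstract}

\maketitle

\section{Introduction}

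This paper is about connecting a set of terminals to the root of a weighted graph when the routes must be fixed before the terminals are known. Two kinds of solution will be compared:

\begin{itemize}
\item Deterministic ones, where one spanning tree has to serve every set of terminals. The best possible ratio to the optimal Steiner tree is denoted $\UST(G)$ (Definition \ref{def:ust}).
\item Random ones, where the tree is drawn from a distribution and only the expected cost of each fixed set matters. These are provided by stochastic embeddings into trees.
\end{itemize}

Our starting point is a recent construction of Aliaga and Medina \cite{AM26}, who separated Nagata dimension from stochastic embeddability into trees. They shrink the large distances of a high-dimensional grid, either by taking a logarithm or by attaching the grid to a larger graph that supplies shortcuts. Random partitions of the shrunken grid are efficient. However, Sperner's lemma only sees the unit cubes, so it still finds a cube that meets many members of a given cover. We apply this idea to spanning trees. The results fall under three headings.

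\subsection*{1. Lower bounds for universal Steiner trees}

Universal Steiner trees were introduced in \cite{JLNRS05}. It was observed there that the online lower bound of Imase and Waxman \cite{IW91} gives $n$-vertex graphs with\footnote{The notation $A\lesssim B$, or $B\gtrsim A$, stands for $A\leq CB$ with an absolute constant $C$. Logarithms are natural.} $\UST(G)\gtrsim\log n$. Bhalgat, Chakrabarty and Khanna \cite{BCK11} and Gorodezky, Kleinberg, Shmoys and Spencer \cite{GKSS10} obtained the same order from expanders of large girth. In the other direction, the upper bound $2^{O(\sqrt{\log n})}$ of \cite{BDRRS12} was improved by Busch, Chen, Filtser, Hathcock, Hershkowitz and Rajaraman \cite{BCFHHR23} to
\begin{equation}\label{eq:seven}
\UST(G)\lesssim\log^7n.
\end{equation}
This left open whether the true order is $\log n$, as it is for the online problem. An argument that also applies to random trees cannot go much further, since random spanning trees achieve $O(\log n\log\log n)$ \cite{AN12} (see also \cite{Haj26}). Our main result answers the question in the negative, by almost a full logarithmic factor.

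\begin{theorem}\label{th:lower}
For every sufficiently large $n$ there is an unweighted rooted graph $G$ with $n$ vertices such that
$$\UST(G)\gtrsim\Big(\frac{\log n}{\log\log n}\Big)^2.$$
\end{theorem}

One of the two factors comes from a girth argument like that of \cite{BCK11}, and the other from Sperner's lemma. Shrinking the grids is what makes the factors multiply. The spanning tree decides where the cell given by Sperner's lemma lies, but after shrinking, that cell is cheap to reach wherever it is. Topological obstructions have been used before for the related universal travelling salesman problem, by Erschler and Mitrofanov \cite{EM23}.

\subsection*{2. Spanning trees vs trees in the metric completion}

Let $\overline G$ be the complete graph on the vertices of $G$, weighted by the distances in $G$. Gupta, Hajiaghayi and R\"acke \cite{GHR06} proved that $\UST(\overline G)\lesssim\log^2n$, which is much better than \eqref{eq:seven}. Clearly $\UST(\overline G)\leq\UST(G)$, and one may ask whether the two quantities are always comparable. They are not.

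\begin{theorem}\label{th:gap}
For every integer $k\geq6$ there is a weighted rooted graph $G_k$ with
$$\UST(G_k)\geq k^2/12\qquad\text{and}\qquad\UST(\overline{G_k})\leq4k.$$
Moreover, $G_k$ has a random spanning tree whose expected cost on each set of terminals is at most $3k$ times the optimum.
\end{theorem}

A spanning tree of $\overline G$ assigns to each vertex a route to the root in $G$, although these routes need not form a tree. Hence the same quadratic gap separates universal Steiner trees from the oblivious Steiner tree problem of \cite{GHR06}, where arbitrary fixed routes are allowed.

\subsection*{3. Shortest path trees and the number of terminals}

A shortest path tree has ratio at most $m$ on sets of $m$ terminals. By \cite{BCK11}, this cannot be improved when $m$ has order $\log n$. We locate the point at which an improvement becomes possible. Below, $\st(S)$ is the optimal cost of connecting $S$ to the root $0$, and $w(T[S])$ is the cost of doing so inside $T$.

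\begin{theorem}\label{th:upper}
Let $G$ be a weighted rooted graph with $n\geq2$ vertices and let $\delta\in(0,1]$. There is a spanning tree $T$ of $G$ such that, for every set $S$ of terminals,
$$w(T[S])\lesssim\delta\sum_{y\in S}d(0,y)+\frac{\log^2n}{\delta}\,\st(S).$$
\end{theorem}

\begin{theorem}\label{th:threshold}
Let $u(n,m)$ be the supremum, over weighted rooted graphs with $n$ vertices, of the best ratio that a spanning tree attains on sets of at most $m$ terminals. For large $n$ and every $m\in\NN$,
$$\min\Big\{m,\Big(\frac{\log n}{\log\log n}\Big)^2\Big\}\lesssim u(n,m)\lesssim\min\big\{m,\sqrt m\,\log n\big\}.$$
The same bounds hold for the largest value of $\UST(G)$ among unweighted $n$-vertex graphs whose vertices all lie within distance $m$ of the root.
\end{theorem}

Thus $u(n,m)$ has order $m$ up to $m=(\log n/\log\log n)^2$, and it is $o(m)$ as soon as $m/\log^2n\to\infty$.

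Two things are not achieved here. For unrestricted graphs and terminal sets we do not close the gap between Theorem \ref{th:lower} and \eqref{eq:seven}. We also obtain no new lower bound for $\UST(\overline G)$.

Section \ref{sec:prelim} fixes notation and recalls the two classical results that we need. Theorem \ref{th:upper} is proved in Section \ref{sec:upper}. The graphs $G_k$ are built in Section \ref{sec:example}, where Theorems \ref{th:lower} and \ref{th:threshold} are deduced, and Theorem \ref{th:gap} is completed in Section \ref{sec:gap}. The lower bounds can be read independently of Section \ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}

A \emph{weighted rooted graph} is a finite connected simple graph $G$ with positive edge weights $w$ and a distinguished vertex $0$. It is \emph{unweighted} if all weights equal $1$. We write $d$ for its geodesic distance, $B(x,r)$ for closed balls of vertices, and $w(F)$ for the total weight of a subgraph $F$.

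A \emph{set of terminals} is a non-empty set $S\subset V(G)\setminus\set0$. The least weight of a subtree of $G$ containing $S\cup\set0$ is denoted $\st(S)$. This number is the same in $G$ and in $\overline G$. In a spanning tree $T$, the \emph{root path} of a vertex $y$ is the path from $y$ to $0$, and the \emph{parent} of $y\neq0$ is the next vertex on that path. The union of the root paths of the elements of $S$ is denoted $T[S]$.

\begin{definition}[Universal Steiner ratio]\label{def:ust}
For $m\in\NN$ we put
$$\UST_m(G)=\min_T\,\max_{|S|\leq m}\frac{w(T[S])}{\st(S)},$$
where $T$ ranges over the spanning trees of $G$ and $S$ over sets of terminals. When there is no restriction on $|S|$ we write $\UST(G)$.
\end{definition}

If the weights of $G$ are integers, its \emph{subdivision} is the unweighted graph $X$ in which each edge $e$ is replaced by a path with $w(e)$ edges. The vertices of $G$ are called \emph{marked} vertices of $X$. For sets of marked terminals, $\st$ is the same in both graphs. In any spanning tree of $X$, the root paths of the marked vertices form the subdivision of a spanning tree of $G$. In particular,
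\begin{equation}\label{eq:subdiv}
\UST_m(X)\geq\UST_m(G).
\end{equation}

\begin{lemma}[Sperner's lemma, \cite{Spe28,Kuh60}]\label{lem:sperner}
Let $J$ be a finite non-empty set, let $N\in\NN$, and let $Q$ be the set of all $x:J\to\NN\cup\set0$ with $\sum_ax(a)=N$. Suppose that $\phi:Q\to J$ satisfies $x(\phi(x))>0$ for every $x$. Then there is $K\subset Q$ with $|K|=|J|$, $\phi(K)=J$ and $\|x-y\|_\infty\leq1$ for all $x,y\in K$.
\end{lemma}

This is the usual Sperner lemma for the Freudenthal--Kuhn triangulation of the simplex. Indeed, in the coordinates given by the partial sums of $x$, two vertices of a cell differ by plus or minus a $0/1$ vector. Hence they differ by at most $1$ in each original coordinate.

\begin{lemma}[Erd\H os and Sachs, \cite{ES63}]\label{lem:girth}
For all integers $k,g\geq3$ there is a $k$-regular bipartite graph of girth at least $g$ with at most $4k^g$ vertices on each side.
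\end{lemma}

The result in \cite{ES63} provides a $k$-regular graph of girth at least $g$ with at most $4k^g$ vertices, and we take its bipartite double cover.

\section{Shortest path trees and random delays}\label{sec:upper}

In this section we prove Theorem \ref{th:upper}. The tree is grown outwards from the root in layers. Within a layer, growth initially proceeds at half speed, and each branch doubles its speed at a random time. The branches that speed up early overtake their neighbours, so few branches reach any given small ball. The use of exponentially distributed starting times is due to Miller, Peng and Xu \cite{MPX13}, and Filtser \cite{Fil20} used it to bound the number of clusters meeting a ball. The role of the two speeds is to keep that bound valid where consecutive layers meet.

We begin with the probabilistic estimate.

\begin{lemma}\label{lem:few}
Let $r,L\in\NN$ and let $(Z_v)$ be finitely many independent random variables with values in $\ZZ\cup\set\infty$ such that
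\begin{equation}\label{eq:hazard}
\PP(Z_v\leq t+1)\leq e^{1/(5r)}\,\PP(Z_v\leq t)\qquad(t\in\ZZ).
\end{equation}
With probability at least $1-2e^{-L}$, at most $6L$ indices $v$ satisfy both $Z_v<\infty$ and $Z_v\leq\min_uZ_u+4r$.
\end{lemma}

\begin{proof}
If $Y$ is a sum of independent indicators and $\EE Y\leq eL$, then
\begin{equation}\label{eq:chernoff}
\PP(Y\geq6L)\leq e^{-6L}\,\EE e^Y\leq e^{-6L+(e-1)eL}\leq e^{-L}.
\end{equation}
Put $\Lambda(t)=\sum_v\PP(Z_v\leq t)$. If $\Lambda(t)<L$ for all $t$, apply \eqref{eq:chernoff} to the number of finite $Z_v$. Otherwise, let $t_0$ be the least integer with $\Lambda(t_0)\geq L$. Then $\PP(\min_uZ_u>t_0)\leq e^{-L}$. By \eqref{eq:hazard} we also have
$$\Lambda(t_0+4r)\leq e^{(4r+1)/(5r)}\Lambda(t_0-1)\leq eL,$$
so \eqref{eq:chernoff} applies to the number of $v$ with $Z_v\leq t_0+4r$.
\end{proof}

Let $X$ be the subdivision of a graph with $n\geq2$ vertices, and put $L=\lceil4\log n\rceil$. By a \emph{stage} we mean a pair $(I,T)$, where $T$ is a spanning tree of $X$ and $I$ is the vertex set of a subtree of $T$ containing $0$, such that the root path of every vertex $y$ enters $I$ after exactly $d(y,I)$ steps.

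\begin{lemma}\label{lem:step}
Let $(I,T)$ be a stage, let $r\in\NN$ and put $s=5Lr$. There are a stage $(I',T')$, a set $C\subset V(X)$ and a map $z:C\to V(X)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $y$ with $d(y,I)\leq s$ belongs to $I'$. The root path in $T'$ of every vertex of $I'$ enters $I$ within $2s$ steps.
\item $V(X)\setminus I'\subset C\subset V(X)\setminus I$, and vertices outside $C$ have the same root path in $T$ and in $T'$.
\item If $y\in C$, then $z(y)$ lies on the root path of $y$ in $T'$, at most $2s+d(y,I')$ steps from $y$.
\item For every marked vertex $x$, the map $z$ takes at most $6L$ values on $C\cap B(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Phi=d(\cdot,I)$ and $U=\set{\Phi=s}$. Since $I$ is connected and contains $0$, the vertices outside $I$ on a subdivided edge form a single segment. There $\Phi$ is the minimum of two affine functions with slopes $1$ and $-1$, so it takes the value $s$ at most twice. Therefore $|U|\leq n+2\binom n2=n^2$.

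Fix an ordering of $U$ and integers $\xi_v\in\set{0,\dots,s-1}$, $v\in U$, to be chosen at the end. Let $z_v$ be the vertex $\xi_v$ steps from $v$ along its root path in $T$, so that $\Phi(z_v)=s-\xi_v$. A walk $(y_0,\dots,y_l)$ with $y_0=z_v$ is \emph{$v$-admissible} if
$$2(s-\xi_v)+i\leq2\Phi(y_i)\qquad(0\leq i\leq l).$$
Let $\Psi_v(y)$ be the least value of $2(s-\xi_v)+l$ over $v$-admissible walks ending at $y$, or $\infty$ if there are none. Set
$$C=\big\{y:\min_v\Psi_v(y)<\infty\big\},\qquad\Psi=\min\big\{2\Phi,\min_v\Psi_v\big\},\qquad I'=\set{\Psi\leq2s}.$$
Every finite value of $\Psi_v(y)$ lies in $(0,2\Phi(y)]$. Hence $C\cap I=\emptyset$, $I=\set{\Psi=0}$, and $\Psi=\min_v\Psi_v$ on $C$. The \emph{label} of $y\in C$ is the first $v$ with $\Psi_v(y)=\Psi(y)$, and we put $z(y)=z_v$.

Extending a walk by one step shows that, for adjacent vertices $p$ and $y$,
\begin{equation}\label{eq:extend}
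\Psi_v(p)+1\leq2\Phi(y)\quad\Longrightarrow\quad\Psi_v(y)\leq\Psi_v(p)+1.
\end{equation}
As $\Psi\leq2\Phi$, it follows that
\begin{equation}\label{eq:lip}
\Psi(y)\leq\Psi(p)+1\ \text{ if }p\in C,\qquad\Psi(y)\leq\Psi(p)+2\ \text{ if }p\notin C.
\end{equation}
If $\Phi(y)\geq s$, the root path of $y$ in $T$ contains some $v\in U$, and the part of that path from $z_v$ to $y$ is $v$-admissible. Thus
\begin{equation}\label{eq:far}
\set{\Phi\geq s}\subset C.
\end{equation}

We define $T'$ by assigning parents. Vertices of $I$ keep their parents. For $y\notin I$ there are two cases.

\medskip
\textbf{Case 1: $y\in C$ has label $v$ and $y\neq z_v$.} The new parent of $y$ is the vertex $p$ that precedes it on a shortest $v$-admissible walk, so $\Psi_v(p)\leq\Psi(y)-1$. If any $u$ satisfies $\Psi_u(p)\leq\Psi(y)-1$, then \eqref{eq:extend} gives $\Psi_u(y)\leq\Psi_u(p)+1\leq\Psi(y)$, and equality must hold throughout. Hence $\Psi(p)=\Psi(y)-1$, and every minimizing index at $p$ is also minimizing at $y$. Since $v$ is one of them, $p$ has label $v$.

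\medskip
\textbf{Case 2: $y\notin C$, or $y\in C$ and $y=z(y)$.} Now $\Psi(y)=2\Phi(y)$, and $y$ keeps its parent $p$ from $T$. We have $\Phi(p)=\Phi(y)-1$. Also $p\notin C$, since otherwise \eqref{eq:lip} would give $\Psi(y)\leq2\Phi(p)+1<2\Phi(y)$.

\medskip
In both cases $\Psi$ decreases by at least $1$ from $y$ to its new parent. So $T'$ is a spanning tree, $I'$ spans a subtree of it, and (a) holds. Property (b) follows from (a), \eqref{eq:far} and Case 2.

Let $y\notin I'$. Then $\Phi(y)>s$, so $y$ falls under Case 1. Consequently its root path enters $I'$ after exactly $\Psi(y)-2s$ steps. By \eqref{eq:far}, all neighbours of vertices outside $I'$ belong to $C$. Applying \eqref{eq:lip} along a shortest path from $I'$ to $y$ gives $\Psi(y)\leq2s+d(y,I')$. Therefore $(I',T')$ is a stage. The last inequality is also true on $I'$. By Case 1, the root path of any $y\in C$ reaches $z(y)$ within $\Psi(y)$ steps, and this proves (c).

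It remains to choose the $\xi_v$ so that (d) holds. Fix a marked vertex $x$. The number $\min_{B(x,r)}\Psi_v$ depends only on $\xi_v$; call it $f_v(\xi_v)$. Increasing $\xi_v$ by one and prepending the parent of $z_v$ in $T$ to an admissible walk lowers all of its arrival times by one. Hence
\begin{equation}\label{eq:mono}
f_v(\xi+1)\leq f_v(\xi)-1,
\end{equation}
where $\infty-1=\infty$. Extend $f_v$ to the integers $\xi\geq s$ by imposing equality in \eqref{eq:mono}.

Now let the $\xi_v$ be independent with $\PP(\xi_v\geq j)=e^{-j/(5r)}$ for $j=0,1,2,\dots$. By \eqref{eq:mono}, the variables $Z_v=f_v(\xi_v)$ satisfy \eqref{eq:hazard}. Moreover $\PP(\xi_v\geq s)=e^{-L}$. Since $(n^2+2n)e^{-L}<1$, there is an outcome in which every $\xi_v$ is less than $s$ and the conclusion of Lemma \ref{lem:few} holds for every marked $x$. Fix this outcome. If $v$ is the label of some $y\in B(x,r)$, then by \eqref{eq:lip}
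$$Z_v\leq\Psi(y)\leq\min_{B(x,r)}\Psi+4r\leq\min_uZ_u+4r.$$
So at most $6L$ labels occur in $B(x,r)$, which gives (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
For $j\geq0$ put $r_j=\lceil(1+\delta)^j\rceil$, $s_j=5Lr_j$ and $R_j=\sum_{i<j}s_i$. Let $j_0=\lceil1/\delta\rceil$, so that $(1+\delta)^{j_0}\geq2$. Summing the geometric series gives
\begin{equation}\label{eq:radii}
s_j\leq4\delta R_j\qquad\text{and}\qquad R_{j+1}\leq\frac{40L}{\delta}\,r_{j-1}\qquad(j\geq j_0).
\end{equation}
Rescale the weights so that all of them exceed $2R_{j_0}$, and round them up to integers. Rounding changes costs by a factor of at most $2$. It is then enough to find a spanning tree of the subdivision $X$ that satisfies the required estimate for marked terminals.

Start with $I_0=\set0$ and a shortest path tree $T_0$. Applying Lemma \ref{lem:step} to $(I_j,T_j)$ and $r_j$ produces $(I_{j+1},T_{j+1})$, a set $C_j$ and a map $z_j$. By (a), eventually $I_j=V(X)$; let $T$ be the tree at that stage. By (b), vertices of $I_j$ have the same root path in $T_j$ and in $T$. By (a),
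$$B(0,R_j)\subset I_j,\qquad\text{and root paths of vertices of $I_j$ have length at most $2R_j$.}$$

Let $S$ be a set of marked terminals and write $S_j=S\cap(I_{j+1}\setminus I_j)$. This set is empty unless $j\geq j_0$. Define the \emph{anchor} of $y\in S_j$ to be $z_j(y)$ if $y\in C_j$, and $z_{j-1}(y)$ otherwise. In the second case $y\in C_{j-1}$ because $y\notin I_j$, and $y$ has the same root path in $T_j$, $T_{j+1}$ and $T$. By (c), in both cases the anchor lies on the root path of $y$ in $T$. The number of steps from $y$ to it is at most
\begin{equation}\label{eq:private}
2s_{j-1}+2s_j\leq16\delta R_j\leq16\delta\,d(0,y).
\end{equation}

Let $Y_j$ be a maximal subset of $S_j$ with mutual distances greater than $r_{j-1}$. By (d), the elements of $S_j$ have at most $12L|Y_j|$ anchors. To bound $|Y_j|$, let $F$ be an optimal Steiner tree for $S$ in $X$. It has $\st(S)$ vertices other than $0$. For fixed $j$, the balls $B(y,r_{j-1}/2)$, $y\in Y_j$, are disjoint, and by (a) they lie in $I_{j+2}\setminus I_{j-1}$. In particular they miss $0$, so each contains at least $r_{j-1}/2$ vertices of $F$. As $j$ varies, no vertex lies in more than three of these balls. Thus
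$$\sum_jr_{j-1}|Y_j|\leq6\st(S).$$
We add up the paths from the terminals to their anchors and from the anchors to the root. Using \eqref{eq:radii} and \eqref{eq:private}, we get
$$w(T[S])\leq16\delta\sum_{y\in S}d(0,y)+\sum_j12L|Y_j|\cdot2R_{j+1}\lesssim\delta\sum_{y\in S}d(0,y)+\frac{L^2}{\delta}\st(S),$$
as required.
\end{proof}

\section{Spanning trees and Sperner's lemma: An example}\label{sec:example}

Fix an integer $k\geq6$. By Lemma \ref{lem:girth}, there is a $k$-regular bipartite graph $H$ of girth at least $9k$ whose sides $A$ and $B$ satisfy $|A|=|B|\leq4k^{9k}$. The elements of $A$ will be called \emph{hubs}. For $b\in B$, let $J_b\subset A$ be the set of its $k$ neighbours, and consider the simplicial grid
$$Q_b=\Big\{x:J_b\to\NN\cup\set0\;:\;\sum_{a\in J_b}x(a)=2k^5\Big\}.$$
The vertex set of $G_k$ is the disjoint union of $\set0$, the set $A$, and the grids $Q_b$, $b\in B$. There are three kinds of edges.
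\begin{itemize}
\item \emph{Grid edges}, of weight $1$, join $x,y\in Q_b$ when $\|x-y\|_\infty=1$.
\item \emph{Shortcuts}, of weight $k$, join $x\in Q_b$ to $a\in J_b$ when $x(a)\geq k^4$.
\item \emph{Root edges}, of weight $k^2$, join every hub to $0$.
\end{itemize}

Every $x\in Q_b$ has a coordinate that is at least $2k^4$, so it has a shortcut. The \emph{centre} $c_b=(2k^4,\dots,2k^4)$ has shortcuts to all hubs in $J_b$. Consequently
\begin{equation}\label{eq:shrink}
d(x,c_b)\leq2k\quad(x\in Q_b),\qquad d(0,y)\leq2k^2\quad(y\in V(G_k)).
\end{equation}
So each grid is small in $G_k$, although its diameter along grid edges is $2k^5$. The next lemma says that a spanning tree still obeys the boundary conditions of the large grid.

\begin{lemma}\label{lem:rainbow}
Let $T$ be a spanning tree of $G_k$ in which every root path has weight less than $k^4$. Then every $Q_b$ contains a set $K_b$ of $k$ pairwise adjacent vertices such that $T[K_b]$ contains all of $J_b$.
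\end{lemma}

\begin{proof}
For $x\in Q_b$, let $\phi(x)$ be the first vertex outside $Q_b$ on the root path of $x$. It is a hub $a\in J_b$, and the vertex $y$ preceding it satisfies $y(a)\geq k^4$. The path from $x$ to $y$ consists of fewer than $k^4$ grid edges, so $x(a)>0$. Lemma \ref{lem:sperner} applies to $\phi$ and provides $K_b$.
\end{proof}

Thus, at a cost of order $k$, we can force the tree to connect $k$ hubs to the root. Reaching those hubs directly would cost about $k^2$. We now do this in $k$ consecutive grids, chosen so that the root paths of most of the hubs stay disjoint for a long time.

\begin{proposition}\label{pr:bad}
For every spanning tree $T$ of $G_k$ there is a set $S$ of at most $k^2$ terminals with
$$\st(S)\leq6k^2\qquad\text{and}\qquad w(T[S])\geq k^4/2.$$
\end{proposition}

\begin{proof}
If the root path of some $y$ has weight at least $k^4$, then $S=\set y$ works by \eqref{eq:shrink}. So we may assume that Lemma \ref{lem:rainbow} applies.

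The parent of a hub $a$ is either $0$ or a vertex of a grid $Q_b$ with $a\in J_b$. Put $\pi(a)=0$ or $\pi(a)=b$ accordingly. Since $|A|=|B|$, the average of $|\pi^{-1}(b)|$ over $b\in B$ is at most $1$. Consider a non-backtracking random walk
$$\gamma=(a_0,b_1,a_1,\dots,b_k,a_k)$$
in $H$ that starts at a uniformly random hub. By regularity, each $b_i$ is uniformly distributed on $B$. We may therefore fix $\gamma$ so that
\begin{equation}\label{eq:inward}
\sum_{i=1}^k|\pi^{-1}(b_i)|\leq k.
\end{equation}
Let $S=K_{b_1}\cup\dots\cup K_{b_k}$.

\medskip
\textbf{Upper bound for $\st(S)$.} Take the root edge of $a_0$. For each $i$, add the shortcuts from $c_{b_i}$ to $a_{i-1}$ and to $a_i$, a shortest path from $c_{b_i}$ to one vertex of $K_{b_i}$, and $k-1$ grid edges spanning $K_{b_i}$. The resulting subgraph is connected. By \eqref{eq:shrink}, its weight is at most $k^2+k(2k+2k+k)=6k^2$.

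\medskip
\textbf{Lower bound for $w(T[S])$.} Since the girth of $H$ exceeds $8k+1$, the ball of radius $4k$ around $a_0$ in $H$ induces a tree $H_0$. We root it at $a_0$. Then $\gamma$ is a path in $H_0$ leading away from $a_0$. Set
$$R=\bigcup_{i=1}^k\big\{a\in J_{b_i}\setminus\set{a_{i-1},a_i}\;:\;\pi(a)\neq b_i\big\}.$$
The $i$-th set in this union consists of children of $b_i$ that are not on $\gamma$. Hence the union is disjoint, and the subtrees of $H_0$ rooted at distinct elements of $R$ are disjoint. By \eqref{eq:inward},
$$|R|\geq k(k-2)-k\geq k^2/2.$$
By Lemma \ref{lem:rainbow}, $T[S]$ contains every element of $R$, and therefore also its root path.

Fix $a\in R$. Let $h_1=a,h_2,\dots,h_q$ be the first $k$ hubs on its root path in $T$, or all of them if there are fewer. Between $h_j$ and $h_{j+1}$ the path runs inside the grid $Q_{\pi(h_j)}$. Thus
$$h_1,\ \pi(h_1),\ h_2,\ \pi(h_2),\ \dots,\ h_q$$
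is a walk in $H$ of length at most $2k-2$. It starts within distance $2k$ of $a_0$, so it stays in $H_0$. By the definition of $R$, its first step, if there is one, leads to a child of $a$. It never returns to $a$, because the $h_j$ are distinct. Hence it stays in the subtree of $H_0$ rooted at $a$. This shows that the lists $h_1,\dots,h_q$ belonging to distinct elements of $R$ are disjoint.

The edge from each $h_j$ to its parent in $T$ belongs to $T[S]$ and has weight at least $k$. If $q<k$, the last of these edges is a root edge. In either case their total weight is at least $k^2$. Distinct hubs give distinct edges, so $w(T[S])\geq k^2|R|\geq k^4/2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:lower} and \ref{th:threshold}]
The graph $G_k$ has at most $1+4k^{9k}\big(1+(2k^5+1)^k\big)$ vertices. Subdividing it adds at most $k^2$ vertices for each hub and each grid vertex. So the subdivision has at most $k^{C_0k}$ vertices, for an absolute constant $C_0$. This is at most $n$ whenever
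$$6\leq k\leq k_n:=\Big\lfloor\frac{c\log n}{\log\log n}\Big\rfloor,$$
where $c>0$ is a small absolute constant. For such $k$, attach leaves to the root of the subdivision until there are exactly $n$ vertices, and call the result $G$. It is unweighted, and all its vertices lie within distance $2k^2$ of $0$. By \eqref{eq:subdiv} and Proposition \ref{pr:bad},
$$\UST(G)\geq\UST_{k^2}(G)\geq k^2/12.$$
The choice $k=k_n$ proves Theorem \ref{th:lower}. The choice $k=\min\{k_n,\lfloor\sqrt{m/2}\rfloor\}$ proves both lower bounds of Theorem \ref{th:threshold} for $m\geq72$. For smaller $m$ they hold because all ratios are at least $1$.

For the upper bounds, observe that in both settings of Theorem \ref{th:threshold}
$$\sum_{y\in S}d(0,y)\leq m\st(S).$$
In the first setting this is because $|S|\leq m$ and $d(0,y)\leq\st(S)$. In the second it is because $|S|\leq\st(S)$ and $d(0,y)\leq m$. So a shortest path tree has ratio at most $m$, which suffices when $m\leq\log^2n$. For larger $m$, apply Theorem \ref{th:upper} with $\delta=(\log n)/\sqrt m$.
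\end{proof}

The same example shows that, when $\delta$ is a small enough constant, the coefficient $\log^2n$ in Theorem \ref{th:upper} is optimal up to a factor of order $(\log\log n)^2$. Indeed, the set in Proposition \ref{pr:bad} satisfies $\sum_{y\in S}d(0,y)\leq2k^4$. If a spanning tree of $G_k$ satisfies $w(T[S])\leq\frac18\sum_{y\in S}d(0,y)+\beta\st(S)$ for all $S$, it follows that $\beta\geq k^2/24$.

\section{Random trees and the metric completion}\label{sec:gap}

We finish by checking that the factor contributed by Sperner's lemma disappears under either relaxation in Theorem \ref{th:gap}. In the metric completion, a grid vertex can bypass the hubs, so the boundary conditions are lost. A random spanning tree does have cells as in Lemma \ref{lem:rainbow}, but a fixed set of terminals is unlikely to contain them. For the latter we use minimum-element sampling, as in \cite{Bro97} and \cite[Section 5]{AM26}.

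\begin{lemma}\label{lem:sample}
For every $b\in B$ there is a random map $h:Q_b\to J_b$ such that each $x$ has a shortcut to $h(x)$, and $\PP(h(x)\neq h(y))\leq k^{-4}$ for every grid edge $\set{x,y}$.
\end{lemma}

\begin{proof}
Let $D_x=\set{(a,j)\in J_b\times\NN:k^4<j\leq x(a)}$. Then $|D_x|\geq2k^5-k\cdot k^4=k^5$, and $|D_x\triangle D_y|\leq k$ for adjacent $x,y$. Order $J_b\times\set{1,\dots,2k^5}$ uniformly at random, and let $h(x)$ be the first coordinate of the least element of $D_x$. If $h(x)\neq h(y)$, then the least element of $D_x\cup D_y$ lies in $D_x\triangle D_y$. This has probability at most $k/k^5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gap}]
Proposition \ref{pr:bad} gives $\UST(G_k)\geq k^2/12$. For the other two statements, let $S$ be a set of terminals and let $F$ be an optimal Steiner tree for $S$ in $G_k$. All weights are at least $1$, so $|S|\leq\st(S)$. Moreover, $F$ contains at most $\st(S)/k$ shortcuts and root edges. Deleting them leaves the isolated vertex $0$ and at most $\st(S)/k$ other components. Each of those is a single hub or lies inside one grid.

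Let $T$ be the spanning tree of $\overline{G_k}$ that joins every hub and every centre $c_b$ to $0$, and every other vertex of $Q_b$ to $c_b$. By the previous paragraph and \eqref{eq:shrink},
$$w(T[S])\leq2k|S|+2k^2\cdot\frac{\st(S)}k\leq4k\st(S).$$

Finally, take the maps $h$ of Lemma \ref{lem:sample} and put $h(a)=a$ for every hub $a$. Let $T$ be the random spanning tree of $G_k$ formed by all root edges and the shortcuts $\set{x,h(x)}$. Delete from $F$, in addition to the edges above, the grid edges on which $h$ is not constant. Then $h$ is constant on each remaining component other than $\set0$. Hence $\EE|h(S)|\leq(k^{-1}+k^{-4})\st(S)$, and
$$\EE\,w(T[S])\leq k|S|+k^2\,\EE|h(S)|\leq3k\st(S).$$
This completes the proof.
\end{proof}

\section*{Statement on AI use}

This paper, including its proofs, was produced by an AI system (Claude, by Anthropic). It has not been refereed.

\end{document}
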